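\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\title{Twisted cohomology of linear systems and\\ the least prime in a divisor class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Ql}{\overline{\Q}_\ell}
\newcommand{\Fqbar}{\overline{\F}_q}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\pH}{{}^{p}\!H}
\newcommand{\red}{\mathrm{red}}
\newcommand{\bwedge}{{\textstyle\bigwedge}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

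\begin{document}
\maketitle

\begin{abstract}
Let $C$ be a curve of genus $g$ over $\F_q$. The Riemann Hypothesis finds prime divisors in a given divisor class once the degree is a little above $2g$. In analogy with the conjectured value of Linnik's constant, one expects them already in degree $(1+\epsilon)g$, unless the class is close to a special one. We prove this, with an asymptotic formula, for every curve over every finite field that is large enough in terms of $\epsilon$ alone. As a consequence we determine the degree of the least prime value of a reduced binary quadratic form over $\F_q[T]$, other than its first coefficient, up to $\epsilon$ times the degree of the discriminant. The main step is an exponential bound, uniform in the curve and the characteristic, for the Betti numbers of a linear system twisted by a representation of the symmetric group.
\end{abstract}

\section{Introduction}

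In this paper we study how the prime divisors of a curve are distributed among its divisor classes. Throughout, $C$ is a smooth, projective, geometrically connected curve of genus $g\geq 2$ over $\F_q$, with canonical class $K$ and class number $h$. For a divisor class $L$ of degree $d$, let $\pi(L)$ be the number of prime divisors in $L$. There are about $q^d/d$ primes of degree $d$, and they fall into $h\approx q^g$ classes. So the natural prediction is
\begin{equation}\label{eq:prediction}
\pi(L)\approx \frac{q^d}{dh}\qquad\text{as soon as } d\geq(1+\epsilon)g .
\end{equation}
This is the analogue for class groups of the conjecture that every reduced residue class modulo $n$ contains a prime of size $n^{1+\epsilon}$. Weil's Riemann Hypothesis gives an error term of size $gq^{d/2}$. That exceeds the main term until $d$ reaches about $2g$, and leaves the range $g<d<2g$ open. Our goal is to treat this range, with $q$ fixed and $g$ arbitrary.

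\para{Distance from the special classes} The prediction \eqref{eq:prediction} cannot hold for every class: if $L$ has a base point, then $\pi(L)\leq 1$. Recall that $L$ is \emph{special} if $H^1(C,L)\neq 0$, and set
\[
\delta(L)=\min\big\{\deg E\ \big|\ E \text{ an effective divisor on } C_{\Fqbar} \text{ with } L-E \text{ special}\big\}.
\]
Thus $\delta(L)=0$ for special classes, and $\delta(L)=1$ for nonspecial classes with a base point. Our main result says that \eqref{eq:prediction} holds whenever $\delta(L)$ is a positive proportion of the genus.

\begin{mainthm}[{\bf Prime Number Theorem in a divisor class}]\label{th:pnt}
For each $\epsilon>0$ there is a constant $q_0(\epsilon)$ with the following property. Let $q\geq q_0(\epsilon)$, let $C$ be any curve of genus $g\geq2$ over $\F_q$, and let $L$ be a class of degree $d$ with $\delta(L)\geq\max(\epsilon g,16)$. Then
\[
\Big|\pi(L)-\frac{q^d}{dh}\Big|\ \leq\ q^{-\delta(L)/8}\cdot\frac{q^d}{dh}.
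\]
In particular, $L$ contains a prime divisor.
\end{mainthm}

There is no condition on the characteristic, so $q$ may be a prime or a power of $2$. The hypothesis on $L$ fails only on an explicit subvariety of the Picard variety, which carries very few rational points.

\begin{maincor}[{\bf Primes of degree \boldmath$(1+\epsilon)g$}]\label{co:linnik}
Let $q$ be large enough in terms of $\epsilon$, and let $d-g\geq\max(\epsilon g,64)$. Every class of degree $d$ contains a prime divisor, unless it can be written over $\Fqbar$ as $K+E-E'$ with $E,E'$ effective and $\deg E=\lfloor (d-g)/4\rfloor$. The proportion of classes that can be so written is at most $q^{-(d-g)/4}$.
\end{maincor}

On a hyperelliptic curve $\delta(L)$ is controlled by reduction theory, and we get a statement about every ideal class.

\begin{maincor}[{\bf Least prime value of a quadratic form}]\label{co:forms}
Let $q$ be odd and large enough in terms of $\epsilon$. Let $Q=ax^2+2bxy+cy^2$ be a form over $\F_q[T]$ with $\deg b<\deg a<\deg c$, and suppose that $\Delta=b^2-ac$ is squarefree of odd degree at least $5$. Then $Q$ represents an irreducible polynomial of every degree
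\[d\geq \deg c+\epsilon\deg\Delta+32.\]
\end{maincor}

The term $\deg c$ is sharp, since all values of smaller degree have the form $ax^2$. When $\deg a$ and $\deg c$ are close, Corollary~\ref{co:forms} produces a prime of norm about $|\Delta|^{1/2+\epsilon}$, where the Riemann Hypothesis gives $|\Delta|^{1+\epsilon}$.

\para{Other statistics} Theorem~\ref{th:pnt} comes from an estimate that applies to every representation $\rho$ of the symmetric group $S_d$. Such a $\rho$ determines a function $F_\rho$ on effective divisors of degree $d$ (see \S\ref{sec:twisted}). For a reduced divisor $D$, the value $F_\rho(D)$ is the character of $\rho$ at the permutation by which Frobenius acts on the points of $D$. Write $D_\red$ for the reduced divisor underlying $D$, and set
\[
z(L)=\dim\big\{D\in|L|\ \big|\ D_\red\text{ is special}\big\},
\]
with the convention $\dim\emptyset=-1$.

\begin{mainthm}[{\bf Equidistribution of factorization statistics}]\label{th:general}
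Let $q$ be any prime power, let $L$ be a nonspecial class of degree $d\geq g$, and put $r=d-g$. For every representation $\rho$ of $S_d$,
\[
\bigg|\sum_{D\in|L|(\F_q)}F_\rho(D)-\frac1h\sum_{\substack{D\geq0\\ \deg D=d}}F_\rho(D)\bigg|\ \leq\ 2^{7d}\,\dim\rho\cdot q^{(r+z(L)+1)/2}.
\]
The exponent of $q$ on the right is at most $r+1-\delta(L)/4$.
\end{mainthm}

The first sum has about $q^r$ terms. Outside a proper subvariety of the Picard variety we have $z(L)=-1$, and there the exponent $r/2$ is that of square-root cancellation. Table A lists some statistics covered by the theorem.

\begin{center}
\begin{tabular}{rlll}
&\underline{Statistic}&\underline{Virtual representation}&\underline{Sum of dimensions}\\[5pt]
(1)&divisor function $d_k$&$(\Q^k)^{\otimes d}$&$k^d$\\[3pt]
(2)&M\"obius function $\mu$&$(-1)^d\,\mathrm{sign}$&$1$\\[3pt]
(3)&von Mangoldt function $\Lambda$&$\sum_i(-1)^i\bwedge^i(\Q^d/\Q)$&$2^{d-1}$
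\end{tabular}\\[6pt]
Table A
\end{center}

\para{Earlier work} Over $\Q$, Thorner--Zaman \cite{TZ} showed that a primitive positive definite form of discriminant $\Delta$ represents a prime of size $O(|\Delta|^{694})$, and GRH gives $O(|\Delta|^{1+\epsilon})$. Sardari \cite{Sar1,Sar2} proved under GRH that almost all classes represent a prime of size $|\Delta|^{1/2+\epsilon}$, and pointed out that classes near the cusp must be exceptions. Zaman \cite{Za} obtained upper bounds for the number of prime values in the optimal range, assuming GRH. Over $\F_q$, Weil's theorem and Parseval's identity likewise show that most classes of degree $(1+\epsilon)g$ contain primes. This does not decide the question for any given class.

For fixed genus and $q\to\infty$, primes in linear systems were counted by Bank--Foster \cite{BF} and Entin \cite{En}. For fixed $q$, Sawin went beyond the Riemann Hypothesis on the projective line, for divisor functions in short intervals \cite{Sa1} and for primes in progressions to squarefree moduli \cite{Sa2}. Sawin--Shusterman \cite{SS} counted prime values of quadratic polynomials in one variable when $q$ is large compared with the characteristic. On hyperelliptic Jacobians, intersections of theta loci were studied by Shende--Tsimerman \cite{ST} and Sawin \cite{Sa3}. We know of no earlier theorem giving \eqref{eq:prediction} for individual classes with $d\leq(2-\epsilon)g$ on arbitrary curves over a fixed field.

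Our results have two limitations. The field must be large in terms of $\epsilon$. Also, the invariant $\delta(L)$ is computed over $\Fqbar$, and we do not decide which classes with $\delta(L)<\epsilon g$ contain primes.

\para{Outline of paper} In Section~\ref{sec:GL} we express our sums through the cohomology of the fibers of the Abel--Jacobi map, and locate the singularities of these fibers. In Section~\ref{sec:stable} we show that the cohomology in high degree does not depend on the fiber. These two sections adapt known arguments, which we credit as they appear. In Section~\ref{sec:betti} we bound the dimension of the remaining cohomology. The bound has to be exponential in $d$, because any larger growth would force $q$ to grow with $g$. This is the main new ingredient. Section~\ref{sec:statistics} contains the proofs of the four results above.

\section{The Abel--Jacobi map and the Grothendieck--Lefschetz formula}\label{sec:GL}

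We fix a prime $\ell$ not dividing $q$ and an isomorphism $\Ql\approx\C$. Cohomology is always taken over an algebraically closed field. Our reference for perverse sheaves is \cite{BBD}.

\subsection{Twisted coefficients}\label{sec:twisted}

Let $C^{(d)}$ be the variety of effective divisors of degree $d$, and let $J^d$ be the Picard variety of classes of degree $d$, so that $|J^d(\F_q)|=h$. We have maps
\[
f\colon C^d\xrightarrow{\ \nu\ }C^{(d)}\longrightarrow J^d .
\]
If $L$ is nonspecial of degree $d=g+r\geq g$, the fiber of $C^{(d)}$ over $L$ is $|L|\approx\PP^r$. The fiber $X_L=f^{-1}(L)$ is then a finite cover of $\PP^r$ with an action of $S_d$.

For a representation $\rho$ of $S_d$, define
\[
\cF_\rho=(\nu_*\Ql\otimes\rho)^{S_d},\qquad \cK_\rho=(Rf_*\Ql[d]\otimes\rho)^{S_d},
\]
and let $F_\rho(D)$ be the trace of Frobenius on the stalk of $\cF_\rho$ at $D$. Writing $t_N$ for the trace function of a complex $N$, the Grothendieck--Lefschetz formula gives
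\begin{equation}\label{eq:GL}
\sum_{D\in|L|(\F_q)}F_\rho(D)=(-1)^d\,t_{\cK_\rho}(L)\qquad\text{for all }L\in J^d(\F_q).
\end{equation}
For squarefree polynomials, this use of $S_d$-representations and the identity in row (3) of Table A can be found in Church--Ellenberg--Farb \cite{CEF}. The extension to repeated factors is as in Gadish \cite{Ga} and Sawin \cite{Sa1}.

\para{Verification of Table A} Let $D=\sum m_xx$ over $\Fqbar$. The stalk of $\cF_\rho$ at $D$ is the space of invariants of $\prod S_{m_x}$ in $\rho$. For $\rho=(\Q^k)^{\otimes d}$, this space has a basis indexed by the decompositions $D=D_1+\cdots+D_k$, and Frobenius permutes the basis. This gives (1).

The space $\bwedge^i\Q^m$ has no $S_m$-invariants for $i\geq2$. So the invariants of $\prod S_{m_x}$ in $\bwedge^*\Q^d$ form the exterior algebra on the distinct points of $D$, and
\[
\sum_i(-t)^iF_{\wedge^i\Q^d}(D)=\prod_{P\leq D}\big(1-t^{\deg P}\big),
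\]
where $P$ runs over primes. The coefficient of $t^d$ gives (2). Dividing by $1-t$ and setting $t=1$ gives (3), where as usual $\Lambda(D)=\deg P$ if $D$ is a multiple of a prime $P$, and $\Lambda(D)=0$ otherwise.

\subsection{Singularities of the fibers}

\begin{lemma}[{\bf The singular locus}]\label{le:sing}
Let $L$ be nonspecial of degree $d=g+r\geq g$. The set of points of $X_L$ at which $f$ is not smooth has dimension $z(L)$, and
\[z(L)\leq r+1-\delta(L)/2.\]
\end{lemma}

\begin{proof}
The differential of $f$ at $(x_1,\ldots,x_d)$ is dual to the restriction map $H^0(K)\to\bigoplus K|_{x_i}$. It is surjective unless some nonzero differential vanishes at every $x_i$, that is, unless $D_\red$ is special for $D=\sum x_i$. Since $\nu$ is finite, this proves the first claim.

Write $\delta=\delta(L)$. Every class of degree $g-2$ is special, so $\delta\leq r+2$, and the inequality holds when $z(L)=-1$. Now suppose that $D\in|L|$ and $D_\red$ is special. Then $\deg(D-D_\red)\geq\delta$. Among the divisors $0\leq E\leq D$ of degree less than $\delta$ in which no point has multiplicity exactly $1$, choose one of maximal degree $e$. We must have $e\geq\delta-2$, since otherwise we could raise a multiplicity in $E$ or add a new double point.

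The effective divisors of degree $e$ with no simple point form a family of dimension at most $e/2$. For each such $E$ the class $L-E$ is nonspecial, so the members of $|L|$ containing $E$ form a linear space of dimension $r-e$. Hence $D$ lies in one of at most two families, each of dimension at most $r-e/2\leq r+1-\delta/2$.
\end{proof}

The proof shows that each critical point of $f$ is supported on a canonical divisor. The critical locus therefore has dimension at most $g-1$, which is why $z(L)=-1$ for general $L$.

\section{Stability of the cohomology in high degree}\label{sec:stable}

In this section we split $\cK_\rho$ into a part that does not depend on $L$ and a part whose stalks lie in low degree. Let $M_\rho=\pH^0(\cK_\rho)$ be the middle perverse cohomology sheaf. The complex $\cK_\rho$ is pure of weight $d$. By the decomposition theorem \cite[5.3.8, 5.4.4, 5.4.5]{BBD}, $M_\rho$ is pure of weight $d$, and over $\Fqbar$ the complex $\cK_\rho$ is a direct sum of shifts of simple perverse sheaves. In particular, $M_\rho$ is geometrically a direct summand of $\cK_\rho$.

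Statements like the following appear in Weissauer \cite{We} and Shende--Tsimerman \cite{ST}. We include a proof valid in every characteristic.

\begin{proposition}[{\bf Constancy away from the middle}]\label{pr:constant}
For $i\neq0$, the perverse sheaf $\pH^i(\cK_\rho)$ is geometrically a shift of a constant sheaf on $J^d$.
\end{proposition}

\begin{proof}
We work over $\Fqbar$, and use a base point to identify $J^d$ with the Jacobian $J$ and to embed $C$ in $J$. It is enough to show that $\cK_d=Rf_*\Ql[d]$ is the sum of a perverse sheaf and of shifts of constant sheaves. This is clear for $d=1$. Let $a,p_1\colon J\times C\to J$ be the addition map and the projection. Then $\cK_{d+1}=Ra_*p_1^*\cK_d[1]$, and the functor $Ra_*p_1^*$ takes a constant sheaf to a sum of shifts of constant sheaves. By induction and the decomposition theorem, we need only check that $Ra_*p_1^*N[1]$ is perverse for each nonconstant simple perverse sheaf $N$.

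Both $a$ and $p_1$ are smooth and proper with connected $1$-dimensional fibers. By \cite[4.2.4, 4.2.6]{BBD}, the perverse sheaf $p_1^*N[1]$ is simple, and its direct image under $a$ is perverse unless it has a nonzero subobject or quotient of the form $a^*N'[1]$. In that case $p_1^*N\approx a^*N'$. Restricting to $J\times\{0\}$ gives $N'\approx N$.

Iterating the isomorphism $a^*N\approx p_1^*N$ shows that the cohomology sheaves of $N$ become constant under the proper surjection $C^g\to J$. They are therefore lisse. They are also constant on $C$, and $\pi_1(C)$ surjects onto $\pi_1(J)$. So $N$ is constant, a contradiction.
\end{proof}

For the stalks of $M_\rho$ we use vanishing cycles, following Katz \cite{Ka} and Sawin \cite{Sa1}.

\begin{proposition}[{\bf Vanishing for the middle part}]\label{pr:vanish}
If $L$ is nonspecial of degree $d=g+r\geq g$, then $\cH^{j-d}(M_\rho)_L=0$ for all $j>r+z(L)+1$.
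\end{proposition}

\begin{proof}
Over $\Fqbar$, there is a dense open set $U$ of nonspecial classes on which $M_\rho$ is concentrated in degree $-g=r-d$. Choose a curve in $J^d$ that passes through $L$ and meets $U$. Let $S$ be the henselization of its normalization at a point over $L$, with geometric generic point $\overline\eta$. Pulling $f$ back to $S$ gives an exact sequence
\[
H^{j-1}(X_L;R\Phi\,\Ql)\longrightarrow H^j(X_L;\Ql)\longrightarrow H^j(X_{\overline\eta};\Ql).
\]
Both fibers have dimension $r$, so $\Ql[r]$ and $R\Psi\,\Ql[r]$ lie in perverse degrees $\leq0$ \cite[4.4.2]{BBD}. The same is then true of the cone $R\Phi\,\Ql[r]$. This cone is supported where $f$ is not smooth, a set of dimension $z(L)$ by Lemma~\ref{le:sing}. By \cite[4.2.4]{BBD}, the first term of the sequence vanishes for $j-1>r+z(L)$.

For such $j$ the specialization map is injective. Passing to the summand $M_\rho$, we see that $\cH^{j-d}(M_\rho)_L$ injects into $\cH^{j-d}(M_\rho)_{\overline\eta}$. The latter is zero because $j>r$.
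\end{proof}

\section{Twisted Betti numbers of linear systems}\label{sec:betti}

For a complex $N$ on a variety $Y$, write $\beta(Y;N)=\sum_i\dim H^i(Y;N)$. Our goal in this section is the following bound.

\begin{theorem}[{\bf Exponential bound for Betti numbers}]\label{th:betti}
Let $L$ be a nonspecial class of degree $d\geq g$. For every representation $\rho$ of $S_d$,
\[\beta(|L|;\cF_\rho)\leq 48^d\dim\rho .\]
\end{theorem}

The variety $X_L$ may be very singular, and the cover $X_L\to|L|$ may be wildly ramified. We will avoid both difficulties by comparing $L$ with a general class on a curve in characteristic $0$. This takes three lemmas.

\subsection{Perverse sheaves on projective space}

By a \emph{generic $j$-plane} in $\PP^r$ we mean the linear subspace given by a geometric generic point of the Grassmannian. For a complex $N$ on $\PP^r$, let $e_j(N)$ be the Euler characteristic of the restriction of $N$ to a generic $j$-plane. We set $e_j(N)=0$ for $j<0$.

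That the numbers $e_j$ control the Betti numbers of a perverse sheaf is one of the principles of \cite{SFFK}. We need an explicit form that passes to subobjects, and we get it from the argument of Beilinson's basic lemma \cite[Lemma 3.3]{Be}.

\begin{lemma}[{\bf Betti numbers of subobjects}]\label{le:sub}
If $N_0\subset N$ are perverse sheaves on $\PP^r$ over an algebraically closed field, then
\[\beta(\PP^r;N_0)\leq 2(r+1)(r+2)\max_j|e_j(N)|.\]
\end{lemma}

\begin{proof}
For $0\leq j\leq r$ put $b_j=(-1)^{r-j}(e_j-2e_{j-1}+e_{j-2})$. Let $i\colon H\to\PP^r$ be a generic hyperplane, with complement $u\colon U\to\PP^r$. We claim that every perverse sheaf $N$ satisfies
\begin{equation}\label{eq:bj}
b_j(N)\geq0,\qquad \beta(U;N)\leq\sum_j b_j(N),\qquad\beta(\PP^r;N)\leq\sum_j(r-j+1)\,b_j(N).
\end{equation}
The lemma follows from this. Indeed the $b_j$ are additive in exact sequences, so $b_j(N_0)\leq b_j(N)\leq4\max_k|e_k(N)|$.

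We prove \eqref{eq:bj} by induction on $r$, the case $r=0$ being clear. The universal hyperplane is smooth over $\PP^r$. Together with generic base change \cite[1.9]{De}, this shows that restriction to a generic hyperplane commutes with direct images and with duality up to shift and twist. In particular $i^*N[-1]$ is perverse, and $i^!N\approx i^*N[-2]$. By definition, $b_j(i^*N[-1])=b_j(N)$ for $j<r$.

Let $H'$ be a second generic hyperplane, independent of $H$, and consider the relative cohomology $H^k(U,U\cap H';N)$. It vanishes for $k>0$, by Artin's vanishing theorem \cite[4.1.1]{BBD} for $N$ on $U$ and for $N[-1]$ on $U\cap H'$. Since $Ru_*$ commutes with restriction to $H'$, we also have
\[H^k(U,U\cap H';N)=H^k_c(\PP^r-H';Ru_*u^*N).\]
Here $Ru_*u^*N$ is perverse and $\PP^r-H'$ is affine, so this group vanishes for $k<0$. The relative cohomology is thus concentrated in degree $0$, and its dimension is its Euler characteristic
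\[(e_r-e_{r-1})-(e_{r-1}-e_{r-2})=b_r(N).\]
This gives $b_r(N)\geq0$ and $\beta(U;N)\leq b_r(N)+\beta(U\cap H';N)$. The localization sequence gives $\beta(\PP^r;N)\leq\beta(U;N)+\beta(H;N)$. Now \eqref{eq:bj} follows from the inductive hypothesis on $H'$ and on $H$.
\end{proof}

Let $R$ be the ring of Witt vectors of $\Fqbar$, with fraction field $F$ and residue characteristic $p$. Because of wild ramification, nearby cycles over $R$ need not preserve the numbers $e_j$. An inequality does hold, and it goes in the direction that we need.

\begin{lemma}[{\bf Nearby cycles on generic planes}]\label{le:nearby}
Let $N$ be a complex on $\PP^r_F$. Let $\Pi$ and $\Pi'$ be generic $j$-planes in the special and generic fibers of $\PP^r_R$, respectively. Then $\beta(\Pi;R\Psi N)\leq\beta(\Pi';N)$.
\end{lemma}

\begin{proof}
Let $G$ be the Grassmannian of $j$-planes over $R$. Pull $N$ back to the universal $j$-plane and push it forward to $G_F$, obtaining a complex $\mathcal G$ whose geometric generic stalk is $R\Gamma(\Pi';N)$. Nearby cycles commute with smooth pullback and proper pushforward. So $R\Gamma(\Pi;R\Psi N)$ is the stalk of $R\Psi\mathcal G$ at the generic point of the special fiber of $G$.

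Let $O$ be the strict henselization of $G$ at this point. The stalk in question is the cohomology of $\mathcal G$ on the spectrum of $O\otimes_R\overline F$. Since $G$ is smooth over $R$, the ring $O$ is a strictly henselian discrete valuation ring with uniformizer $p$, and $O\otimes_R\overline F$ is a field. This field contains all roots of $p$, hence the maximal tame extension of the fraction field of $O$. Its absolute Galois group $\Gamma$ is therefore a pro-$p$ group. As $\ell\neq p$, we conclude that $H^i(\Pi;R\Psi N)\approx H^i(\Pi';N)^\Gamma$ for every $i$.
\end{proof}

\subsection{Euler characteristics in characteristic zero}

The next computation is a variant of the one behind de Jonqui\`eres' formula \cite[Chapter VIII]{ACGH}.

\begin{lemma}[{\bf General linear systems}]\label{le:euler}
Let $C$ be a curve of genus $g\geq2$ over $\C$, and let $d=g+r\geq g$. For all $L$ in a dense Zariski open subset of $J^d$, the restriction of $\cF_\rho$ to $|L|$ satisfies $|e_j(\cF_\rho)|\leq6^d\dim\rho$ for every $j$.
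\end{lemma}

\begin{proof}
Let $B$ be the Grassmann bundle of pairs $(L,\Pi)$, where $L$ is nonspecial and $\Pi\subset|L|$ is a $j$-plane. It suffices to bound $\chi(\Pi;\cF_\rho)$ for $(L,\Pi)$ in a dense open subset of $B$. Put $c=r-j$.

For a sequence $w=(w_1,\ldots,w_s)$ of positive integers with sum $d$, let
\[X^w=\big\{(x_1,\ldots,x_s)\in C^s\ \big|\ \textstyle\sum w_ix_i\in\Pi\big\}.\]
If $\sigma\in S_d$ has cycle lengths $w$, then its fixed set in $\nu^{-1}(\Pi)$ is $X^w$, and its Lefschetz number is $\chi(X^w)$. Suppose that $w$ has $k_i$ entries equal to $i$. Then the permutations of this cycle type make up a proportion $1/(\prod w_i\prod k_i!)$ of $S_d$, and $w$ has $s!/\prod k_i!$ rearrangements. Averaging against the character of $\rho$ gives
\begin{equation}\label{eq:average}
|\chi(\Pi;\cF_\rho)|\leq\dim\rho\sum_w\frac{|\chi(X^w)|}{s!\,w_1\cdots w_s},
\end{equation}
where the sum is over all ordered sequences $w$.

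As $(L,\Pi)$ varies in $B$, the schemes $X^w$ form a Grassmann bundle over an open subset of $C^s$. By generic smoothness, a general $X^w$ is empty or smooth of the expected codimension $g+c$. Let $\eta_i\in H^2(C^s)$ be the class of a point in the $i$th factor, let $\xi=\sum w_i\eta_i$, and let $\omega$ be the pullback of the class of a point under the map $C^s\to J^d$ given by $\sum w_ix_i$. The normal bundle of $|L|$ in $C^{(d)}$ is trivial, and the hyperplane class of $|L|$ pulls back to $\xi$. So $X^w$ has class $\omega\xi^c$, and its normal bundle has total Chern class $(1+\xi)^c$. Therefore
\begin{equation}\label{eq:chern}
\chi(X^w)=\int_{C^s}\omega\cdot\Big(\frac{\xi}{1+\xi}\Big)^c\cdot\prod_{i=1}^s\big(1+(2-2g)\eta_i\big).
\end{equation}

We expand \eqref{eq:chern} using $\eta_i^2=0$. The terms correspond to decompositions $\{1,\ldots,s\}=A\sqcup M\sqcup I$ with $|I|=g$. Write $a=|A|$ and $m=|M|$.
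\begin{itemize}
\item The last factor contributes $(2-2g)^a\prod_{i\in A}\eta_i$.
\item The middle factor contributes $\gamma_m\,m!\prod_{i\in M}w_i\eta_i$, where $\gamma_m$ is its coefficient of $\xi^m$. We have $|\gamma_m|\leq2^m$.
\item The integral of $\omega\prod_{i\notin I}\eta_i$ is the degree of the map $C^g\to J$ given by $\sum_{i\in I}w_ix_i$. Multiplication by $w_i$ acts on $H_2(J)$ by $w_i^2$, and the sum map $C^g\to J$ has degree $g!$. So this degree is $g!\prod_{i\in I}w_i^2$.
\end{itemize}
There are $s!/(a!\,m!\,g!)$ decompositions of given sizes. Hence
\[
|\chi(X^w)|\leq s!\prod_i w_i^2\sum_{a\geq0}\frac{(2g)^a\,2^{s-g-a}}{a!}\leq s!\,(3/2)^g\prod_i 2w_i^2 .
\]
By \eqref{eq:average} we get $|\chi(\Pi;\cF_\rho)|\leq(3/2)^g\,n_d\dim\rho$, where $n_d=\sum_w\prod_i2w_i$. These numbers satisfy $n_0=1$ and $n_d=\sum_{k=1}^d2k\,n_{d-k}$. Since $\sum_{k\geq1}2k\,4^{-k}=8/9$, induction gives $n_d\leq4^d$. The lemma follows because $g\leq d$.
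\end{proof}

\subsection{Lifting to characteristic zero}

We will use the following theorem on complete intersections; see Illusie \cite[\S\S1--2]{Il}. \emph{If $\mathcal X$ is a flat local complete intersection of relative dimension $r$ over $R$, then $\Ql[r]$ is perverse on both fibers, and}
\begin{equation}\label{eq:illusie}
0\to\Ql[r]\to R\Psi\,\Ql[r]\to R\Phi\,\Ql[r]\to0
\end{equation}
\emph{is an exact sequence of perverse sheaves on the special fiber.}

\begin{proof}[Proof of Theorem~\ref{th:betti}]
Lift $C_{\Fqbar}$ to a smooth projective curve $\mathcal C$ over $R$, and identify $\overline F$ with $\C$. The Picard scheme of $\mathcal C$ is smooth, so the lifts of $L$ are Zariski dense in its generic fiber. Choose a lift $\mathcal L$ whose generic fiber lies in the open set of Lemma~\ref{le:euler}. Since $L$ is nonspecial, $|\mathcal L|\approx\PP^r_R$.

Let $\mathcal X\subset\mathcal C^d$ be the fiber of $f$ over $\mathcal L$. It is locally cut out by $g$ equations, and its fibers have dimension $d-g$. So it is a flat local complete intersection over $R$. Push \eqref{eq:illusie} forward along the finite map $\nu$, tensor with $\rho$, and take $S_d$-invariants. If $N_0$ and $N$ denote the restrictions of $\cF_\rho[r]$ to the special and generic fibers of $\PP^r_R$, we obtain an inclusion of perverse sheaves
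\[N_0\subset R\Psi N.\]

Put $\lambda=2(r+1)(r+2)$. The restriction of $N$ to a generic $j$-plane $\Pi'$ is perverse up to shift, so Lemmas~\ref{le:sub} and~\ref{le:euler} give $\beta(\Pi';N)\leq\lambda\,6^d\dim\rho$. By Lemma~\ref{le:nearby}, the same bound holds for $|e_j(R\Psi N)|$. A second application of Lemma~\ref{le:sub} gives
\[\beta(|L|;\cF_\rho)\leq\lambda^2\,6^d\dim\rho .\]
Finally $r\leq d-2$, so $\lambda\leq2d(d-1)\leq2^{d+1}$ and $\lambda^26^d\leq4\cdot24^d\leq48^d$.
\end{proof}

\section{Statistics of divisors in a class}\label{sec:statistics}

Weil's theorem gives $(\sqrt q-1)^{2g}\leq h\leq(\sqrt q+1)^{2g}$. We will use this in the form
\begin{equation}\label{eq:h}
(q/12)^g\leq h\leq(4q)^g .
\end{equation}

\subsection{General statistics}

\begin{proof}[Proof of Theorem~\ref{th:general}]
A geometrically constant sheaf has the same Frobenius trace at every point of $J^d(\F_q)$. So by Proposition~\ref{pr:constant}, the function $t_{\cK_\rho}-t_{M_\rho}$ is constant. In view of \eqref{eq:GL}, the quantity that we must bound is
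\[
\Big|\,t_{M_\rho}(L)-\frac1h\sum_{L'\in J^d(\F_q)}t_{M_\rho}(L')\Big| .
\]

The eigenvalues of Frobenius on $\cH^{j-d}(M_\rho)_L$ have absolute value at most $q^{j/2}$. This space is geometrically a summand of $H^j(|L|;\cF_\rho)$. Proposition~\ref{pr:vanish} and Theorem~\ref{th:betti} therefore give
\[|t_{M_\rho}(L)|\leq48^d\dim\rho\cdot q^{(r+z(L)+1)/2}.\]

The sum over $L'$ is the alternating trace of Frobenius on $H^*(J^d;M_\rho)$. Since $M_\rho$ is perverse, this cohomology lies in degrees at most $g$, and the eigenvalues have absolute value at most $q^{(d+g)/2}$. Its dimension is at most that of $(H^*(C^d)\otimes\rho)^{S_d}$. A permutation with $s$ cycles acts on $H^*(C^d)$ with trace at most $(2g+2)^s$ in absolute value. Averaging over $S_d$ bounds the dimension by
\[\binom{2g+d+1}{d}\dim\rho\leq2^{2g+d}\dim\rho.\]
By \eqref{eq:h}, the average of $t_{M_\rho}$ is thus at most $96^d\dim\rho\cdot q^{r/2}$ in absolute value. Since $48^d+96^d\leq2^{7d}$ for $d\geq2$, the estimate follows. The last sentence of the theorem is Lemma~\ref{le:sing}.
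\end{proof}

\subsection{Prime divisors}

\begin{proof}[Proof of Theorem~\ref{th:pnt}]
Write $\delta=\delta(L)$ and $r=d-g$. Every class of degree at most $g-2$ is special, and no class of degree above $2g-2$ is. So
\[
r\geq\delta-2,\qquad\delta\leq d\leq2g+\delta\leq\kappa\delta,\qquad\text{where }\kappa=1+2/\epsilon .
\]
Below, $c_1,c_2,\ldots$ are constants depending only on $\epsilon$.

The sum of $\Lambda$ over all effective divisors of degree $d$ is $|C(\F_{q^d})|$, which differs from $q^d$ by at most $(2g+1)q^{d/2}$. We apply Theorem~\ref{th:general} to the representations in row (3) of Table A. Since $\delta\geq16$, we have $1-\delta/4\leq-3\delta/16$, and so
\begin{equation}\label{eq:psi}
\Big|\sum_{D\in|L|(\F_q)}\Lambda(D)-\frac{q^d}{h}\Big|\leq2^{8d}q^{r+1-\delta/4}+(2g+1)12^gq^{r-d/2}\leq c_1^\delta\,q^{r-3\delta/16}.
\end{equation}

Next we remove the divisors $D=nP$ with $P$ prime and $n\geq2$. Suppose first that $n\leq4\kappa$. The divisor $(n-1)P$ has degree at least $\delta/2$, so over $\Fqbar$ it contains an effective divisor $E$ of degree $\lceil\delta/2\rceil<\delta$. Then
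\[h^0(P)\leq h^0(L-E)\leq r+1-\delta/2,\]
and the class of $P$ contains at most $2q^{r-\delta/2}$ effective divisors. This class is one of the at most $n^{2g}$ solutions of $nL'=L$. These values of $n$ therefore contribute at most $c_2^\delta q^{r-\delta/2}$ to the sum in \eqref{eq:psi}. If instead $n>4\kappa$, then $\deg P<\delta/4$, and the total contribution is at most
\[
\sum_{1\leq e<\delta/4}|C(\F_{q^e})|\leq\delta(2g+2)q^{\delta/4}\leq c_3^\delta\,q^{r-\delta/2}.
\]

By \eqref{eq:h} we have $q^r\leq4^gq^d/h$. Combining these estimates gives
\[
\Big|d\,\pi(L)-\frac{q^d}{h}\Big|\leq c_4^\delta\,q^{-3\delta/16}\cdot\frac{q^d}{h},
\]
and the theorem holds with $q_0(\epsilon)=c_4^{16}$.
\end{proof}

\subsection{The exceptional classes}

A rational class may have the form $K+E-E'$ over $\Fqbar$ without having that form over $\F_q$. So we cannot count the exceptions in Corollary~\ref{co:linnik} by counting pairs $(E,E')$. We use a degree bound instead.

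\begin{lemma}[{\bf Points on difference varieties}]\label{le:difference}
Let $m,e\geq0$ with $n=m+e\leq g$. Let $W$ be the image of the map from $C^{(m)}\times C^{(e)}$ to the Picard variety given by $(E,E')\mapsto K+E-E'$. Then $|W(\F_q)|\leq2^{10g}q^n$.
\end{lemma}

\begin{proof}
Let $\theta$ be the class of the theta divisor. By Poincar\'e's formula, the image of $C^{(g-i)}$ in the Jacobian has class $\theta^i/i!$. Negation acts trivially on even cohomology, so $C^{(m)}\times C^{(e)}$ pushes forward to the nonzero class $\binom nm\theta^{g-n}/(g-n)!$. Hence $\dim W=n$, and
\[\int_W\frac{\theta^n}{n!}\leq\binom nm\binom gn\leq3^g .\]

After translating by a rational class, we may assume that $W\subset J^{2g-1}$. Fix a rational class $H$ of degree $4g-2$, and let
\[
Y=\big\{(A,B)\in C^{(2g-1)}\times C^{(2g-1)}\ \big|\ [A]\in W,\ A+B\in|H|\big\}.
\]
This is a $\PP^{g-1}\times\PP^{g-1}$-bundle over $W$. So it has dimension $N=n+2g-2$, and $|Y(\F_q)|\geq q^{2g-2}|W(\F_q)|$. The sum map $Y\to|H|$ is finite, with at most $2^{4g-2}$ points in each fiber. Let $Y'$ be its image.

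The hyperplane class of $|H|$ pulls back to $\xi_1+\xi_2$, where $\xi_1$ and $\xi_2$ are the classes of the loci on which $A$ or $B$ contains a fixed point. The class $\xi_k^{g-1+i}$ is represented on $C^{(2g-1)}$ by a copy of $C^{(g-i)}$, so it pushes forward to $\theta^i/i!$. Therefore
\[
\deg Y'\leq\int_Y(\xi_1+\xi_2)^N=\sum_{i=0}^n\binom{N}{g-1+i}\binom ni\int_W\frac{\theta^n}{n!}\leq2^{N+n}3^g\leq2^{4g-2}3^g .
\]
A projective variety of dimension $N$ has at most $|\PP^N(\F_q)|\leq2q^N$ times its degree many rational points \cite[Proposition 12.1]{GL}. It follows that $|W(\F_q)|\leq2^{8g}3^gq^n\leq2^{10g}q^n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:linnik}]
Put $r=d-g$, $m=\lfloor r/4\rfloor$ and $e=2g-2-d+m$. By Serre duality, $\delta(L)\leq m$ if and only if $L=K+E-E'$ for effective divisors of degrees $m$ and $e$. Every other class has $\delta(L)>r/4\geq\max(\epsilon g/4,16)$, and contains a prime by Theorem~\ref{th:pnt}.

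If $e<0$ there are no exceptions. Otherwise $m+e\leq g-r/2$. By Lemma~\ref{le:difference} and \eqref{eq:h}, the proportion of exceptions is at most $2^{14g}q^{-r/2}$. This is at most $q^{-r/4}$ once $q\geq2^{56/\epsilon}$.
\end{proof}

\subsection{Binary quadratic forms}

On a curve with a pencil of small degree, a nonspecial class can be moved far from the special ones at little cost in degree.

\begin{lemma}[{\bf Twisting by a pencil}]\label{le:pencil}
If $L_0$ is nonspecial and $h^0(H)\geq2$, then $\delta(L_0+mH)>m$ for every $m\geq0$.
\end{lemma}

\begin{proof}
Every point of $C$ lies on a member of $|H|$. So if $E$ is effective of degree at most $m$, then $mH-E$ is equivalent to an effective divisor. Adding an effective divisor to a nonspecial class gives a nonspecial class.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:forms}]
Write $\deg\Delta=\deg a+\deg c=2g+1$. Let $C$ be the curve $Y^2=\Delta(T)$, which has genus $g$ and a single point $\infty$ at infinity. The elements $\alpha=ax+(b+Y)y$ with $x,y\in\F_q[T]$ form an ideal $\mathfrak a$ of $\F_q[T,Y]/(Y^2-\Delta)$. Its divisor $A$ has degree $\deg a$. The norm of $\alpha$ is $a\,Q(x,y)$, and the degree of this norm is the order of the pole of $\alpha$ at $\infty$. So the class $L_d=(d+\deg a)\infty-A$ has degree $d$, and
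\[H^0(L_d)=\big\{(x,y)\ \big|\ \deg Q(x,y)\leq d\big\}.\]
Our assumptions on the degrees of $a,b,c$ give
\[\deg Q(x,y)=\max(\deg a+2\deg x,\ \deg c+2\deg y).\]

For $d=\deg c$ these formulas give $h^0(L_d)=(\deg c-\deg a+3)/2=d-g+1$. Thus $L_d$ is nonspecial for this $d$, and so for all larger $d$. Now let $t=d-\deg c\geq\epsilon\deg\Delta+32$. Lemma~\ref{le:pencil} with $H=2\infty$ gives $\delta(L_d)>t/2\geq\epsilon g+16$. By Theorem~\ref{th:pnt} and \eqref{eq:h}, the class $L_d$ contains at least $4^{-g}q^{d-g}/2d$ primes.

The number of members of $|L_d|(\F_q)$ with $y=0$ is at most $2q^{(d-\deg a)/2}\leq2q^{d-g-t/2}$. Since $g$ and $d$ are $O_\epsilon(t)$, this is smaller than the number of primes when $q$ is large in terms of $\epsilon$. So we can find $\alpha$ with $y\neq0$ and $(\alpha)=\mathfrak a\mathfrak p$, where $\mathfrak p$ is a prime ideal of degree $d$.

The polynomial $Q(x,y)$ generates the norm of $\mathfrak p$. It is therefore irreducible of degree $d$, unless $\mathfrak p$ is generated by a polynomial $P\in\F_q[T]$. But then $\alpha/P$ would be an element of $\mathfrak a$ at which $Q$ takes a constant value. Since $\deg c>0$, this would force $y=0$.
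\end{proof}

\end{document}
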